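\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\wt}{\widetilde}
\nc{\ol}{\overline}
\nc{\bK}{{\mathbf K}}
\nc{\bF}{{\mathbf F}}
\nc{\bG}{{\mathbf G}}
\nc{\BC}{{\mathbb C}}
\nc{\BP}{{\mathbb P}}
\nc{\BZ}{{\mathbb Z}}
\nc{\CO}{{\mathcal O}}
\nc{\CC}{{\mathcal C}}
\nc{\CD}{{\mathcal D}}
\nc{\CE}{{\mathcal E}}
\nc{\CL}{{\mathcal L}}
\nc{\CN}{{\mathcal N}}
\nc{\CS}{{\mathcal S}}
\nc{\CV}{{\mathcal V}}
\nc{\CY}{{\mathcal Y}}
\nc{\Bun}{\on{Bun}}
\nc{\Sch}{\on{Sch}}
\nc{\val}{\on{val}}
\nc{\len}{\on{len}}
\nc{\CT}{\on{CT}}
\nc{\la}{\langle}
\nc{\ra}{\rangle}
\nc{\hf}{\tfrac12}

\title[Hecke eigenvalues for Mumford curves]{Galois parameters of Hecke eigenfunctions for Mumford curves}
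\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bK$ be a $p$-adic field and $G=PGL_2$. The Hecke operators of $G(\bK((t)))$ at the critical level act on half-densities on the stack of $G$-bundles on a curve over $\bK$. We study their spectrum for curves of any genus $\geq 2$ that are close to a maximally degenerate curve.

We attach explicit candidate eigenvalues to regular collections of representations of the Weil group of $\bK$ in $SL_2(\BC)$, indexed by the edges of the dual graph. We prove that such a collection occurs in the $L^2$-spectrum if and only if it solves a system of Bethe equations written in terms of local $\gamma$-factors.
\end{abstract}

\maketitle

\section*{Introduction}

\ssec{}

Let $\bK$ be a finite extension of ${\mathbb Q}_p$ and $\bF=\bK((t))$. Following Kapranov \cite{Kap}, Gaitsgory and Kazhdan \cite{GK1} set up a representation theory of reductive groups over $\bF$. They found that left and right translations act on functions on $G(\bF)$ at different levels. The two levels meet at the critical one, where functions are replaced by half-densities. At this level one has commuting Hecke operators \cite{BK1}. They act on half-densities on the stack $\Bun(X)$ of $G$-bundles on a curve $X$ over $\bK$ (see \cite{GK2}, \cite{Ko}, \cite{EFK1}), and their eigenfunctions are the automorphic forms of the theory.

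The basic problem is to find the Galois side. Over $\BC$ the expected answer is given by real opers \cite{Te}, \cite{EFK1}. Over $\bK$, Braverman and Kazhdan ask in the introduction to \cite{BK2} for a description of the spectrum by Galois data of any kind. For curves with good reduction, cusp forms on the special fiber are expected to account for a small part of it \cite{BK2}, \cite{BKPW}. Some eigenvalues have been computed for $\BP^1$ with four marked points \cite{EFK2} and with two \cite{BK3}. For $PGL_2$, Polishchuk \cite{Po} has proved that the Hecke operators are compact.

\ssec{}

In this paper we give an answer for $G=PGL_2$ and sufficiently degenerate Mumford curves, in terms of the Weil group $W_\bK$ of the field $\bK$ itself.

Let $\Gamma$ be a connected trivalent graph. Take a line with three marked points for each vertex $v$. For each edge $e$, with halves $h$ and $\bar h$, glue the corresponding lines by $t_ht_{\bar h}=q_e\in\bK^*$. Call the resulting curve $X_q$.

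A \emph{parameter} $\sigma$ assigns to each edge a representation $\sigma_e:W_\bK\to SL_2(\BC)$, so that the three representations at each vertex form a regular triple (Sect.~\ref{triples}). This means that certain $\gamma$-factors have no zeros or poles, and that the triple product has root number $1$. Wildly ramified irreducible representations are allowed, and so is $p=2$.

By the local Langlands correspondence each vertex carries three representations of $G(\bK)$, and these admit a unique invariant trilinear form up to a scalar. Its kernel in the Kirillov models is a function $\beta_v$ on the $v$-th line, which we normalize up to a sign. Suppose that $\sigma_e=\chi\oplus\chi^{-1}$, and let $\sigma',\sigma''$ be the other two representations at the vertex of $h$. The sign of $\beta_v$ then singles out a square root $\kappa_h(\chi)$ of $\gamma(\hf,\chi^{-1}\otimes\sigma'\otimes\sigma'')$. To such an edge we attach the \emph{Bethe equation}
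\begin{equation}\label{bethe}
\chi(q_e)\,\kappa_h(\chi)\,\kappa_{\bar h}(\chi)=\frac{\gamma(0,\chi^{-2})}{\gamma(0,\chi^{2})}.
\end{equation}
An edge with irreducible $\sigma_e$ carries no equation. Theorem~\ref{main} says the following.

\medskip

\emph{Bound the conductors of the $\sigma_e$, and let all $q_e$ be small enough. There exists a square-integrable Hecke eigenfunction on $\Bun(X_q)$ whose eigenvalue on $X_q(\bK)$ is given by the functions $\pm\beta_v$ if and only if the equations \eqref{bethe} hold for some choice of signs.}

\medskip

Different parameters give different eigenvalues. The eigenfunctions so obtained account for all but a proportion $O(1/\min\val(q_e))$ of the half-densities of a given level on the space of Schottky bundles. We also find that all solutions of \eqref{bethe} are simple, and that $\chi+\chi^{-1}$ is real for each of them, although no unitarity is assumed.

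\ssec{}

After the preliminaries of Sect.~\ref{prelim}, we compute in Sect.~\ref{three} the Hecke eigenvalues for a line with three marked points. In Sect.~\ref{schottky} we transfer this computation to $X_q$. Since $\bK$ is non-archimedean, the transfer has no error term, and \eqref{bethe} appears as the condition that two eigenvalues match along a neck. The necessity of \eqref{bethe} is completed in Sect.~\ref{whit}. Sufficiency is proved in Sect.~\ref{main section}: we compute enough moments of the spectral measure to isolate any given solution.

Several ideas are borrowed. Over $\BC$, quantization conditions attached to a pants decomposition were proposed in \cite{NRS} and \cite{Te}. Trivalent graphs labelled by representations are used for compact groups in \cite{Ty}, and for local fields in \cite{VW}. Asymptotics of Hecke operators at a marked point were studied in \cite{EFK2}, \cite{EFK3}. The degeneration in Sect.~\ref{schottky} is Gieseker's \cite{Gi}, and Sect.~\ref{whit} adapts Drinfeld's construction \cite{Dr}. Formula \eqref{gaudin} is an analogue of the Gaudin--Korepin norm formula \cite{Kor}.

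\ssec{}

The theorem does not describe the whole spectrum of a fixed curve: the required smallness of $q$ depends on the bound for the conductors, and non-regular triples are not treated. We also do not determine multiplicities, nor the relative signs of the $\beta_v$ on parts of $\Gamma$ that are joined only by edges with irreducible $\sigma_e$.

\section{Preliminaries}\label{prelim}

\ssec{}

Let $\CO_\bK$ be the ring of integers and $\varpi$ a uniformizer. We fix a non-trivial additive character $\psi$, which is used in all $\gamma$-factors. The measure $dx$ is self-dual, and $d^\times y=dy/|y|$. We identify characters of $\bK^*$ and of $W_\bK$. Put $G=PGL_2$, $\bG=G(\bK)$, $\bG_0=G(\CO_\bK)$, and
$$a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \mathsf w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad U=\{n(x)\}.$$
We write $\len(g)=m$ if $g\in\bG_0a(\varpi^m)\bG_0$ with $m\geq0$. The normalized principal series with parameter $\chi\oplus\chi^{-1}$ is denoted by $I(\chi)$.

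\ssec{}\label{center}

We will use the Bernstein center \cite{Be}. The center $R$ of a cuspidal block of $\bG$ is $\BC$. A principal block consists of the subquotients of the $I(\chi)$ with $\chi|_{\CO_\bK^*}=\chi_0$ fixed. These $\chi$ form a torus with coordinate $X=\chi(\varpi)$. The center $R$ is $\BC[X^{\pm1}]$ if $\chi_0^2\neq1$, and $\BC[X+X^{-1}]$ otherwise. Elements of $R$ are made to act by zero on the other blocks. The \emph{degree} of a Laurent polynomial is the largest absolute value of an exponent.

For $c\in\bK^*$ let $z_c$ be the central element equal to $\chi(c)+\chi(c)^{-1}$ on $I(\chi)$ and to $0$ on cuspidal representations. It acts on any normalized Jacquet module as $a(c)+a(c^{-1})$, and
\begin{equation}\label{cheb}
z_cz_{c'}=z_{cc'}+z_{c/c'}.
\end{equation}
On a principal block, the $z_c$ with $|\val(c)|\leq k$ span the elements of $R$ of degree $\leq k$.

Fix a principal congruence subgroup $J\subsetneq\bG_0$. Let $\CC(m)$ be the space of $J$-biinvariant functions on $\bG$ supported on $\len\leq m$.

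\begin{lem}\label{support}
There exists $C_0$ such that $z_c\,\CC(m)\subset\CC(m+|\val(c)|)$ for $m\geq C_0$, and such that $\CC(m)$ lies in the sum of the spaces $z_c\,\CC(C_0)+\CC(C_0)$ with $|\val(c)|\leq m$.
\end{lem}

\begin{proof}
For $|y|\leq1$ put $[y]=|y|^{-1/2}e_J*\delta_{a(y)}*e_J$, so that $[y][y']=[yy']$. Let $|\val(c)|\leq1$. The element $z_c[\varpi]-[c\varpi]-[\varpi/c]$ has zero image in the Jacquet module of the regular representation, so a power of $[\varpi]$ kills it. Hence $z_c[y]=[cy]+[y/c]$ for all small $y$. Both assertions follow by induction, using \eqref{cheb}.
\end{proof}

\ssec{}

Let $\CY$ be a smooth algebraic stack over $\bK$ with affine diagonal. Its space $\CS(\CY)$ of Schwartz half-densities (\cite{GK2}, \cite{BK2}) is spanned by locally constant compactly supported sections of $|\omega_V|\otimes|\omega_\CY|^{-1/2}$ on $V(\bK)$, for smooth charts $V\to\CY$. A section is identified with its integral along the fibers of any smooth map of charts. Analytic families with surjective Kodaira--Spencer map may be used as charts too, as one sees by taking fiber products with algebraic ones.

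Let now $T$ be a closed polydisc, and let $\CY$ be such a stack, smooth over $\on{Spec}\CO(T)$. Given $t_0\in T(\bK)$ and $f\in\CS(\CY_{t_0})$, represent $f$ on the fiber of a chart $V\to\CY$, extend it to $V(\bK)$, and restrict it to the other fibers. We call the resulting $f_t\in\CS(\CY_t)$ the \emph{continuation} of $f$.

\begin{lem}\label{cont}
Any two continuations of $f$ agree for $t$ close to $t_0$.
\end{lem}

\begin{proof}
Take $V$ surjective on $\bK$-points. Then $\CS(\CY_t)$ is the cokernel of the difference of the two integrations from $(V\times_\CY V)_t$ to $V_t$. A relation at $t_0$ extends to $V\times_\CY V$. Finally, a locally constant compactly supported section that vanishes on one fiber vanishes on the nearby ones.
\end{proof}

We will apply this to $G$-bundles on projective families of nodal curves.

\ssec{}

Let $y$ be a smooth closed point of a curve $X$. The stack of elementary modifications at $y$ has two smooth proper projections $p,p'$ to $\Bun(X)$. The Beilinson--Drinfeld isomorphism identifies $p'^*\omega_{\Bun}$ with $p^*\omega_{\Bun}\otimes\omega_p^2$, up to a line depending only on $y$. It gives the Hecke operator $H_y$ on $\CS(\Bun(X))$, with values in $|\omega_{X,y}|^{-1/2}$; see \cite{EFK1}, \cite{BK2}. These operators commute. The construction is local at $y$ and works in families. So it applies to bundles with framings at other points, and it commutes with continuation.

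Let $X$ be smooth of genus $\geq2$, with $X(\bK)\neq\emptyset$. In this case we keep only those $\bK$-points of $\Bun(X)$ that come from rank $2$ vector bundles. They form an open and closed set, stable under modifications. Let $L^2$ be the space of square-integrable half-densities on the locus of stable bundles without automorphisms.

\begin{thm}[Polishchuk, {\cite[Theorem A]{Po}}]\label{compact}
For $x\in X(\bK)$ the operator $H_x$ extends to a compact operator on $L^2$.
\end{thm}

\begin{cor}
Integration along the fibers of charts defines a map $\CS(\Bun(X))\to L^2$.
\end{cor}

\begin{proof}
Fix a bundle $\CE$ and $x\in X(\bK)$. Over an uncountable algebraically closed field every bundle is isomorphic to $\CE$ away from $x$. So for some $k$ the tower of $\BP^1$'s parametrizing $k$ successive modifications of $\CE$ at $x$ dominates a component of $\Bun(X)$. Its $\bK$-points are Zariski dense, so one of them gives a stable $\CE'$ without automorphisms. Let $\phi\geq0$ be a bump at $\CE'$. A small bump at a point over $\CE$ in any chart is then majorized by a multiple of $H_x^k\phi\in L^2$.
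\end{proof}

(This corollary is also announced in \cite{Po}.) By Fubini's theorem every $H_y$ acts on the image of $\CS(\Bun(X))$ by its integral formula, and is symmetric there. An \emph{eigenfunction} with eigenvalue $\beta$ is a non-zero $\Psi\in L^2$ such that $\la H_yf,\Psi\ra=\beta(y)\la f,\Psi\ra$ for all closed points $y$ and all $f\in\CS(\Bun(X))$.

\section{The line with three marked points}\label{three}

\ssec{}\label{triples}

A triple of semisimple representations $\sigma_i:W_\bK\to SL_2(\BC)$, $i\in\BZ/3$, is called \emph{regular} if:
\begin{itemize}
\item each $\sigma_i$ is irreducible, or equals $\chi\oplus\chi^{-1}$ with $\chi^2\neq1,|\cdot|^{\pm1}$;
\item $\sigma_1\otimes\sigma_2\otimes\sigma_3$ does not contain $|\cdot|^{\pm1/2}$;
\item $\epsilon(\hf,\sigma_1\otimes\sigma_2\otimes\sigma_3)=1$. This is automatic if some $\sigma_i$ is reducible.
\end{itemize}
Let $\pi=\pi_1\otimes\pi_2\otimes\pi_3$ be the corresponding irreducible representation of $\bG^3$. We write $W_i$ for the $\psi$-Whittaker function of $v_i\in\pi_i$, and $W_i(y)=W_i(a(y))$. By Prasad's theorem \cite{Pr1}, \cite{Pr2}, the third condition means that $\on{Hom}_\bG(\pi,\BC)$ is a line. Let $L^0$ be a generator.

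We realize $\BP^1$ as the projectivization of the plane $c_1+c_2+c_3=0$. The marked points are $c_i=0$, with coordinates $t_i=-c_i/c_{i-1}$. Sections of $|\omega|^{-1/2}$ are functions of $c$ that are homogeneous of degree $1$. Near a marked point we always trivialize $\omega$ by $dt_i/t_i$.

Let $\CN$ be the stack of $G$-bundles on $\BP^1$ framed at the marked points. The space $N=\CS(\CN)$ is a smooth representation of $\bG^3$. Since all stabilizers are unipotent, the strata $\CO(k)\oplus\CO$ give a filtration of $N$, whose subquotients $N^k$ are the spaces of sections on the strata (cf. \cite[Sect.~2]{BK3}).

Fix a block $\Theta$ of $\bG^3$ containing a regular triple. Let $R$ be its center, and let $d\in R$ vanish exactly at the non-regular triples.

\begin{prop}\label{structure}
\emph{(a)} $N_\Theta[1/d]=N^0_\Theta[1/d]\oplus N^1_\Theta[1/d]$.

\emph{(b)} For a regular triple, the invariant functionals on $N\otimes\pi$ have a basis consisting of $L^0$ (on $N^0$) and of
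$$L^1(v)=\int W_1(y)W_2(y)W_3(y)|y|^{-1}d^\times y\qquad(\text{on }N^1).$$

\emph{(c)} Every endomorphism of $N^0_\Theta[1/d]$ is multiplication by an element of $R[1/d]$.
\end{prop}

Here and below zeta integrals are understood by analytic continuation.

\begin{proof}
For $k\geq1$ the automorphism group of $\CO(k)\oplus\CO$ is $\{a(y)\}\ltimes H^0(\CO(k))$, and the normal space to its stratum is $H^1(\CO(-k))$. So $a(y)$ acts on the relevant line of densities by $|y|^{(k-1)/2-(k+1)/2}=|y|^{-1}$. For any smooth $\pi$, the invariant functionals on $N^k\otimes\pi$ are therefore the $H^0(\CO(k))$-invariant functionals $L$ on $\pi$ with $L(a(y)v)=|y|L(v)$.

For $k\geq2$ the group $H^0(\CO(k))$ maps onto $U^3$. So $L$ factors through the Jacquet module, and the exponents satisfy $\chi_1\chi_2\chi_3=|\cdot|^{-1/2}$. This proves (a).

For $k=1$ write $\CO(1)$ as the sheaf of logarithmic $1$-forms, framed by residues. Its sections form the group $U_0=\{(n(\xi_i))\mid\sum\xi_i=0\}$. The space $\pi_{U_0}$ is an extension of $\pi_{U^3}$ by $C_c^\infty(\bK^*)$, and $|y|$ is not an eigencharacter of $\pi_{U^3}$. This proves (b).

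Let $\Pi=\bigotimes\Pi_i$, where $\Pi_i$ is the cuspidal representation or the universal principal series over $\BC[X_i^{\pm1}]$. This is a projective generator of $\Theta$, so $M\mapsto(M\otimes\Pi)_{\bG^3}$ is exact and faithful on the block. It sends $N^0$ to $\Pi_\bG$. We claim that $\Pi_\bG[1/d]$ is free of rank one over the localized ring of Laurent polynomials.

If all $\Pi_i$ are cuspidal, this is Prasad's theorem. If $\Pi_1$ is induced, $\Pi_\bG$ is the space of twisted torus coinvariants of $(\Pi_2\otimes\Pi_3)_U$. The latter is an extension of $(\Pi_2)_U\otimes(\Pi_3)_U$ by $C_c^\infty(\bK^*)$ with coefficients in the Whittaker coinvariants, which are free of rank one. The quotient has no homology once $d$ is inverted, and the claim follows. So an endomorphism acts by a function of the $X_i$. Its value depends only on the isomorphism class of $\pi$, so it lies in $R[1/d]$.
\end{proof}

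In particular, let $D$ be a sum of two $\bK$-points or a closed point of degree $2$, away from the marked points. The corresponding operator $H_D$ acts on $N^0_\Theta[1/d]$ by a function $\beta_D\in R[1/d]$.

\begin{lem}\label{tail}
Let $L$ be an invariant functional on $N\otimes\pi$, and let $v\in\pi$ have zero image in $\pi_{U^3}$. Then the distribution $L(\cdot\otimes v)$ on $\CN$ vanishes near $\CO(2)\oplus\CO$ with its standard framing.
\end{lem}

\begin{proof}
We may take $v=uv'-v'$, where $u\in U^3$ is viewed as an automorphism of $\CO(2)\oplus\CO$. Let $\CE_\xi$ be the one-parameter versal deformation. Then $u$ extends to an isomorphism $\CE_\xi\to\CE_{\xi'}$ with $\xi'=\xi+O(\xi^2)$. Correcting by the torus, we get an automorphism of the family. For small $\xi$ it acts trivially on $|\omega_\CN|$ and takes $v'$ to $uv'$.
\end{proof}

\begin{thm}\label{pants}
For a regular triple there is a non-zero section $\beta$ of $|\omega|^{-1/2}$ on the unmarked $\bK$-points, unique up to sign, such that $\beta_{x+x'}=\beta(x)\beta(x')$. After rescaling the operators $H_x$ by a positive constant independent of the triple, the following holds.

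\emph{(a)} If all $W_i$ lie in $C_c^\infty(\bK^*)$, then, up to a non-zero factor independent of $v$,
$$L^0(v)=\int_{c_1+c_2+c_3=0}\beta(c)\,W_1(c_1)W_2(c_2)W_3(c_3)\frac{dc_1dc_2}{|c_1c_2c_3|}.$$

\emph{(b)} Near the $i$-th marked point, uniformly on $\Theta$, we have $\beta=0$ if $\sigma_i$ is irreducible, and otherwise
\begin{equation}\label{two terms}
\beta=\sum_{\chi\subset\sigma_i}\frac{\kappa_i(\chi)}{\gamma(0,\chi^{-2})}\,\chi(t_i).
\end{equation}

\emph{(c)} The numbers $\kappa_i(\chi)$ are determined up to a common sign by the relations
\begin{gather*}
\kappa_i(\chi)\kappa_i(\chi^{-1})=1,\qquad \kappa_i(\chi)^2=\gamma(\hf,\chi^{-1}\otimes\sigma_{i+1}\otimes\sigma_{i+2}),\\
\kappa_{i+1}(\chi')=\chi'(-1)\,\gamma(\hf,\chi\chi'^{-1}\otimes\sigma_{i+2})\,\kappa_i(\chi)\qquad(\chi\subset\sigma_i,\ \chi'\subset\sigma_{i+1}).
\end{gather*}
\end{thm}

\begin{proof}
Write $H_xL^1=b(x)L^0$ and $H_xL^0=b'(x)L^1$. By commutativity $\beta_{x+x'}=b(x)b'(x')=b(x')b'(x)$. We claim that
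\begin{align}
b(c)L^0(v)&=\int_{U\backslash\bG}\prod_iW_i(a(c_i)g)\,dg,\label{b}\\
L^0(v)&=\int b'(c)\prod_iW_i(c_i)\frac{dc_1dc_2}{|c_1c_2c_3|}\qquad\text{if }W_i\in C_c^\infty(\bK^*).\label{b'}
\end{align}

The $1$-form with residues $c_i$ vanishes at the point $c$. It gives a modification $\CO\oplus\CO\to\CO(1)\oplus\CO$ at that point, which acts on the framings by $a(c)=(a(c_i))_i$. All other modifications of $\CO\oplus\CO$ are obtained from it by $\bG_0$. So $H_xL^1(v)$ is the average of $L^1(a(c)kv)$ over $k\in\bG_0$, which is \eqref{b}.

In the other direction, one modification of $\CO(1)\oplus\CO$ is $\CO(2)\oplus\CO$. It does not contribute, by Lemma~\ref{tail}. The others give $\int L^0(a(c)^{-1}n(\xi)v)\,d\xi$, over $\xi\in U_0/\bK c$. On $C_c^\infty(\bK^*)^{\otimes3}$ the functional $L^0$ is a homogeneous distribution on the plane $\sum c_i=0$. By Fourier inversion the integral is $L^1(v)$ times the value of this distribution at $c$. This is \eqref{b'}.

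In both computations the Beilinson--Drinfeld isomorphism contributes a factor $|\varphi(c)|^{1/2}$, with $\varphi$ invertible on $c_1c_2c_3\neq0$ and independent of $\pi$. So $\varphi$ is a monomial. Cyclic symmetry and homogeneity force the exponents written above. We absorb the two constants into the normalization of $H_x$ and of the Haar measures.

\medskip

If $\pi_i$ is cuspidal, \eqref{b} vanishes for small $t_i$. Suppose all three are cuspidal. Then $b'\neq0$ by \eqref{b'}. Moreover $\pi$ is a projective $\bG$-module, so $L^0$ lifts to a map $\pi\to I(|\cdot|^{1/2})$. Its value at $1\in\bG$ is a superposition, by a distribution in $c$, of the functionals $L^1(a(c)v)$. Taking a $\bG_0$-fixed $v$ with $L^0(v)\neq0$, we get $b\neq0$. This settles the cuspidal case.

\medskip

Let now $\pi_1=I(\chi)$. For $f\in I(\chi)$ put $W_f(g)=\int f(\mathsf wn(x)g)\psi(-x)dx$. Then
$$W_f(y)=\chi^{-1}(y)|y|^{1/2}\int f(\mathsf wn(x))\psi(-xy)\,dx,$$
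and $f(\mathsf wn(x))=\chi^{-2}(x)|x|^{-1}f(1)$ for large $x$. Suppose $f^\pm\in I(\chi^{\pm1})$ have the same Whittaker function $W$. Tate's functional equation gives, for small $y$ and $g\in\bG_0$,
\begin{equation}\label{germ}
W(a(y)g)=|y|^{1/2}\sum_\pm\gamma(0,\chi^{\mp2})^{-1}\chi^{\pm1}(y)f^\pm(g).
\end{equation}
Introduce the Rankin--Selberg form
$$Z_1(\chi)(v)=\int_{U\backslash\bG}f^+(g)W_2(g)W_3(a(-1)g)\,dg,\qquad W_{f^+}=W_1,$$
and define $Z_i(\chi)$ by cyclic permutation. These are non-zero multiples of $L^0$. Substituting \eqref{germ} into \eqref{b}, we see that $b$ has the form \eqref{two terms}, with $Z_i(\chi)/L^0$ in place of $\kappa_i(\chi)$. The range of validity depends only on the level of a vector with $L^0(v)\neq0$. By quasi-compactness this level is bounded on the regular locus of $\Theta$.

The local functional equation for $GL_2\times GL_2$ \cite{Ja} reads
$$Z_1(\chi^{-1})=\gamma_0\,Z_1(\chi),\qquad\gamma_0=\gamma(\hf,\chi\otimes\sigma_2\otimes\sigma_3)=\gamma(\hf,\chi^{-1}\otimes\sigma_2\otimes\sigma_3)^{-1}.$$
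If also $\pi_2=I(\chi')$ and $W_2=W_{f'}$, unfolding gives
\begin{align*}
Z_1(\chi)(v)&=\int_\bG f^+(g)f'(\mathsf wg)W_3(a(-1)g)\,dg,\\
Z_2(\chi')(v)&=\chi'(-1)\int_\bG f^+(g)f'(\mathsf wg)W_3(a(-1)\mathsf wg)\,dg.
\end{align*}
Both converge when $\pi_3$ is tempered and $\chi,\chi'$ have small positive exponents. Integrate first over the torus, and apply the functional equation for $GL_2\times GL_1$ \cite{JL}. We get $Z_2(\chi')=\chi'(-1)\gamma(\hf,\chi\chi'^{-1}\otimes\sigma_3)Z_1(\chi)$.

It remains to find $b'/b$. Take $L^0=Z_1(\chi)$ and $W_i\in C_c^\infty(\bK^*)$. The function
$$F(g)=\int W_2(a(y)g)W_3(a(-y)g)\chi(y)|y|^{-1/2}d^\times y$$
lies in $I(\chi^{-1})$. By Parseval's formula,
$$L^0(v)=\int f^+(\mathsf wn(x))F(\mathsf wn(x))\,dx=\chi(-1)\int W_1(y)W_F(-y)\,d^\times y.$$
Let $W_1$ be supported near $0$, apply \eqref{germ} to $W_F$, and compare with \eqref{b'}. We find that the coefficient of $\chi^{-1}(t_1)$ in $b'$ is $\gamma(0,\chi^2)^{-1}$. In $b$ it is $\gamma_0\,\gamma(0,\chi^2)^{-1}$. So $b'=b/\gamma_0$ and $\beta=\pm\gamma_0^{-1/2}b$, which gives all the assertions.
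\end{proof}

Points of degree $2$ detect the irreducible $\sigma_i$. The next lemma is a three-point version of a result of \cite{BK3}.

\begin{lem}\label{character}
Let $\pi_1$ be cuspidal. Let $y$ be a point of degree $2$ close enough to the first marked point, and let $A$ be a matrix with eigenvalue $t_1(y)$. Then $\beta_y=c(y)\on{tr}\pi_1(A)/\deg(\pi_1)$, where $\deg$ is the formal degree and $c(y)>0$ does not depend on $\pi$. In particular, the numbers $\beta_y$ determine $\pi_1$.
\end{lem}

\begin{proof}
The modifications of $\CO\oplus\CO$ at $y$ that are not of type $\CO(2)\oplus\CO$ are given by $t_1-A$, with $A$ running over its conjugacy class. By Lemma~\ref{tail},
$$\beta_yL^0(v)=\int L^0(Av_1\otimes(1-A)v_2\otimes v_3)\,dA$$
for an invariant measure $dA$. Choose $r<1$ such that $1-A$ fixes $v_2$ when $\|A\|<r$.

Suppose $\|A\|=|\lambda|\geq r$. Since $\on{tr}A$ and $\det A$ are small, after conjugating by $GL_2(\CO_\bK)$ we may assume that $A=\left(\begin{smallmatrix}0&\lambda\\-\det A/\lambda&\on{tr}A\end{smallmatrix}\right)$. The lower unipotent matrix with entry $x$ fixes $v_2$, $(1-A)v_2$ and $v_3$ when $|x|\max(1,|\lambda|)^2$ is small. Its conjugate by $A^{-1}$ is $n(-x\lambda^2/\det A)$. So we may average $v_1$ over a large compact subgroup of $U$, and the integrand vanishes. The same argument applies with $1-A$ replaced by $1$.

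The integral is therefore $\int L^0(Av_1\otimes v_2\otimes v_3)\,dA$, an elliptic orbital integral of a matrix coefficient of $\pi_1$. Harish-Chandra's formula evaluates it. The last assertion follows from the orthogonality of elliptic characters.
\end{proof}

\section{Schottky bundles}\label{schottky}

\ssec{}

Let $\Gamma$ be a finite connected trivalent graph, with loops allowed. Denote by $V$, $E$ and $\vec E$ its sets of vertices, edges and half-edges. Order the half-edges at each vertex cyclically, and orient each edge $e=(h,\bar h)$. Attach to each vertex a copy of the line of Sect.~\ref{triples}, so that each half-edge gets a coordinate $t_h$.

For $0<|q_e|<1$ remove the discs $|t_h|\leq|q_e|$, and identify the annuli $|q_e|<|t_h|,|t_{\bar h}|<1$ by $t_ht_{\bar h}=q_e$. This defines a smooth projective curve $X_q$. The family extends to $q_e=0$, where it acquires a node. Put $\ell_e=\val(q_e)$.

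For $g\in\bG^E$ let $\CE_g$ be the bundle obtained by gluing trivial bundles by the constant matrices $g_e$. The group $\bG^V$ acts on $\bG^E$ by changing the trivializations.

\begin{lem}\label{inj}
\emph{(a)} If $\len(g_e)<\ell_e$ for all $e$, the analytic map $[G^E/G^V]\to\Bun(X_q)$ induces an isomorphism of tangent complexes at $g$.

\emph{(b)} Put $m_e=\len(g_e)+\len(g'_e)$. Suppose that $m_e<2\ell_e$ for every edge, and that $\sum m_e<\sum\ell_e$ along every simple cycle. Then every isomorphism $\CE_g\simeq\CE_{g'}$ comes from $\bG^V$.
\end{lem}

\begin{proof}
Let $\phi_v$ be matrix-valued analytic functions on the pieces. Suppose that on the annulus of a half-edge $h$, leading from $v$ to $v'$, we have $\phi_v=A_h\phi_{v'}+\text{const}$ with a constant linear operator $A_h$. Write
$$\phi_v=\text{const}+\sum_h\sum_{k\geq1}a_{h,k}t_h^{-k},\qquad M_v=\max\|a_{h,k}\|.$$
The positive Laurent coefficients of $\phi_{v'}$ on each of its annuli are bounded by $M_{v'}$. Hence $M_v\leq\max_h|q_e|\,\|A_h\|\,M_{v'}$. If some $\phi_v$ is not constant, follow the maximizing half-edges until a vertex repeats. We get a simple cycle, or an edge traversed back and forth, along which
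\begin{equation}\label{cycle}
\prod|q_e|\,\|A_h\|\geq1.
\end{equation}

For (a) take $A_h=\on{Ad}(g_e)^{\pm1}$, of norm $|\varpi|^{-\len(g_e)}$. Then \eqref{cycle} is impossible. So the map from the cohomology of $\Gamma$ with adjoint coefficients to that of $\on{ad}\CE_g$ is bijective on $H^0$ and injective on $H^1$. The two Euler characteristics agree.

For (b) lift $g,g'$ to $GL_2$. The isomorphism lifts to vector bundles after a twist by a line bundle of degree $0$. By \cite{MD} this line bundle is given by constant transition functions $\lambda_e$. These can be changed by periods, whose valuations are the classes $(\ell_e\alpha_e)_e\in H^1(\Gamma,\BZ)$, $\alpha\in H_1(\Gamma,\BZ)$. The operator $\phi\mapsto\lambda_eg'_e\phi g_e^{-1}$ and its inverse have norms $|\varpi|^{\pm\mu_e-m_e/2}$, where
$$\mu_e=\val(\lambda_e)+\hf\val(\det g'_e/\det g_e).$$
Give $H_1(\Gamma,\mathbb R)$ the norm $(\sum\ell_e\alpha_e^2)^{1/2}$, and choose $\lambda$ so that the class of $\mu$ has minimal dual norm. Then $|\sum\mu_e\alpha_e|\leq\hf\sum\ell_e\alpha_e^2$ for all $\alpha\in H_1(\Gamma,\BZ)$. This excludes \eqref{cycle} for simple cycles. On an edge traversed back and forth $\mu_e$ cancels, and $m_e<2\ell_e$ excludes it.
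\end{proof}

The proof works over any finite extension of $\bK$, and in (a) one may allow $q_e=0$.

\ssec{}\label{sch}

By Lemma~\ref{inj}(a) the invariant volume forms on $G^E$ and $G^V$ define a generator $\nu$ of $\omega_{\Bun}$ at $\CE_g$. For $f\in C_c^\infty(\bG^E)$ supported on $\len(g_e)<\ell_e$, let $\Sch(f)\in\CS(\Bun(X_q))$ be the class of $f\,dg\,|\nu|^{-1/2}$. If the supports of $f$ and $f'$ satisfy the inequalities of Lemma~\ref{inj}(b), then
\begin{equation}\label{gram}
\la\Sch(f),\Sch(f')\ra=(f,f'):=\int_{\bG^V}\int_{\bG^E}f(\gamma\cdot g)\ol{f'(g)}\,dg\,d\gamma.
\end{equation}

A \emph{parameter} is a collection $\sigma=(\sigma_e)_{e\in E}$ giving a regular triple at each vertex. From now on $\Theta$ is a block of $\bG^E$ containing a parameter, and $R$ is its center. Let $E'\subset E$ be the set of edges where $\Theta$ is principal, and $\wt R=\BC[X_e^{\pm1},\,e\in E']\supset R$. Let $d\in R$ be the product of the elements $d$ attached to the vertices. For $D$ on one of the lines we have $\beta_D\in R[1/d]$. For $m\in\BZ^E$ put $\CC(m)=\bigotimes\CC(m_e)$. We denote by $\CT$ the constant term of an element of $\wt R$.

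\begin{lem}\label{planch}
Let $f,f'\in C_c^\infty(\bG^E)$, and let $k$ be large. There exists $\rho\in R$ such that $(p\,d^kf,d^kf')=\CT(p\rho)$ for all $p\in R$. For a given parameter $\sigma$ in $\Theta$ one can choose $f,f'$ so that $\rho(\sigma)\neq0$.
\end{lem}

\begin{proof}
Apply the Plancherel formula for $\bG^E$ to the inner integral in \eqref{gram}. The cube of Harish-Chandra's function $\Xi$ is integrable on $\bG$, so we may integrate over $\bG^V$ first. The twisted Steinberg representations are killed by $d$. On unitary characters the Plancherel density is a constant multiple of $\gamma(0,\chi^2)\gamma(0,\chi^{-2})$, which is a unit of $R[1/d]$.

At each vertex we get the integral over $\bG$ of a product of three matrix coefficients. It equals $\text{const}\cdot L^0(v)\ol{L^0(v')}$ with a non-zero constant. For three cuspidal representations this follows from Schur orthogonality. Otherwise it is \cite[Lemma 3.4.2]{MV}, with $L^0=Z_i(\chi)$ and a constant independent of the unitary characters.

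Let $\Phi_\chi(f)$ be the contraction of $\pi(f)\in\bigotimes_e\pi_e\otimes\pi_e^\vee$ with the forms $L^0$. Then $\Phi_\chi(f)$ lies in $\wt R[1/d]$, and $\Phi_\chi\neq0$ at every parameter. The function $\rho$ is a constant times the Plancherel density times $\Phi_\chi(d^kf)\ol{\Phi_{\bar\chi^{-1}}(d^kf')}$. Both assertions follow.
\end{proof}

The next proposition covers almost the entire domain of $\Sch$.

\begin{prop}\label{sewing}
Let $D$ be a sum of two $\bK$-points, or a point of degree $2$, on one of the lines. For large $k$ there exists $C$, independent of $q$, such that
$$H_D\Sch(d^kf)=\Sch(d^k\beta_Df)\qquad\text{for all }f\in\CC(\ell-C).$$
For $D=x+x'$ the choice of $k$ and $C$ is uniform for $x,x'$ in a compact set of unmarked points.
\end{prop}

\begin{proof}
Introduce parameters $u_e,w_e$ with $|u_e|\leq1$ and $w_e$ small. For each $e=(h,\bar h)$ blow up the locus $t_h=u_e=0$ in the constant family of lines. Put $t'_h=t_h/u_e$, and glue by $t'_ht_{\bar h}=w_e$. We obtain a projective family of nodal curves $X'_{u,w}$. If all $u_e\neq0$, then $X'_{u,w}=X_q$ with $q_e=u_ew_e$.

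Let $\CN_\Gamma=\prod_v\CN$ and $N_\Gamma=\bigotimes_vN$. Pull a framed bundle back to the blow-up, and modify it along the exceptional divisors in the direction given by the framing. Locally this replaces $\CO\oplus\CO$ by $\CO\oplus(t_h,u_e)$. The result is framed at $t'_h=0$, and we glue at the nodes by the framings. This defines maps
$$j_u:\CN_\Gamma\to\Bun(X'_{u,0}).$$
For $u_e\neq0$ this is gluing by $a(u_e)$. For $u_e=0$ it is a modification at $h$, followed by gluing in $\CO(1)\oplus\CO$ on the exceptional line. That bundle is rigid, and its automorphisms move the framings at the two ends by independent unipotent groups. Modification at $h$ is an isomorphism between stacks of bundles framed modulo a unipotent group. So $j_u$ is smooth for all $u$.

The ratio of $j_u^*\omega_{\Bun}$ and $\omega_{\CN_\Gamma}$ is a determinant computed at the marked points. It is therefore pulled back from the polydisc of the $u$'s, and we trivialize it. Integration along $j_u$ then commutes with Hecke operators at unmarked points.

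Trivial bundles with framings $\gamma\in\bG^{\vec E}$ can be glued for all small $w$, using the constant frames. This gives a relative analytic chart near $w=0$. For $u_ew_e\neq0$ the bundle obtained is $\CE_g$ with $g_e=\gamma_{\bar h}^{-1}a(u_e)\gamma_h$. For $n\in C_c^\infty(\bG^{\vec E})$ let $n_u$ be its push-forward under $\gamma\mapsto g$. We claim that for $(u,w)$ near $(u^0,0)$
\begin{equation}\label{cont of j}
\text{the continuation of }j_{u^0}(n)\text{ equals }c(u)\Sch(n_u),
\end{equation}
with $c(u)>0$ independent of $n$.

We only have to compare trivializations of $\omega_{\Bun}$. On $w=0$ it has the generator $\nu_0$ coming from $\CN_\Gamma$. The ratio $\nu/\nu_0$ is an invertible regular function on $G^{\vec E}\times\mathbb G_m^E$, hence a monomial $\varphi(u)$. By Lemma~\ref{inj}(a), near $w=0$ the section $\nu/\varphi(u)$ is a generator away from $\prod u_e=0$. It is thus locally a monomial in $u$ times a generator, and restriction to $w=0$ shows that the monomial is $1$. So $\nu/\varphi(u)$ is a generator extending $\nu_0$, which gives \eqref{cont of j}.

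The space $\CC(\ell-C)$ is spanned by the $n_u$ with $\val(u_e)\leq\ell_e-C$, where $n$ runs over the finite-dimensional space of functions on $(\bG_0/J)^{\vec E}$. The map $n\mapsto n_u$ commutes with the Bernstein center. By Proposition~\ref{structure}, $H_D(d^kn)=d^k\beta_Dn$ in $N_\Gamma$ for these $n$ and large $k$. Apply $j_{u^0}$, Lemma~\ref{cont} and \eqref{cont of j}. We get the required identity for $(u,w)$ near $(u^0,0)$. Since $\CO_\bK^E$ is compact, it holds whenever all $\val(w_e)$ are at least some $C$. For the last assertion, include $x$ and $x'$ among the parameters.
\end{proof}

\ssec{}

For $n\in N_\Gamma$ let $[n]_q\in\CS(\Bun(X_q))$ be the continuation of $j_1(n)\in\CS(\Bun(X_0))$. By \eqref{cont of j}, $\Sch(f)$ has this form for every fixed $f$. Fix an edge $e=(h,\bar h)$. Let $H(t)$ be the Hecke operator at $t_h=t$, normalized by $dt/t$.

\begin{prop}\label{neck}
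Let $n\in N_\Gamma$, and let $z_\varpi$ act on it at $h$. If $t$, $q_e/t$ and the $q_{e'}$ with $e'\neq e$ are small enough, then
$$\bigl(H(\varpi t)+H(t/\varpi)\bigr)[n]_q=H(t)[z_\varpi n]_q.$$
\end{prop}

\begin{proof}
Blow up only at $e$, and consider the sections $t'_h=c$ of the resulting family. By Lemma~\ref{cont} it is enough to prove the identity on the central fiber. There the sections are points of the exceptional line, and our bundles are trivial on that line.

Let $i_c$ be the map that sends a point of $\CN_\Gamma$ to the glued bundle, modified at $c$ in the standard direction. The Hecke operator at $c$ sends our element to $i_c(n^\natural)$, where $n^\natural$ is the average of $n$ over $\bG_0$ acting diagonally at $h$ and $\bar h$. The modified bundle is $\CO(1)\oplus\CO$ on the exceptional line. Hence $i_1$ factors through the Jacquet module at $h$. Moreover $i_c=i_1\circ a(c)^{\pm1}$ as maps of stacks, and the two identifications of canonical bundles differ by a power of $c$.

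With the normalized action on the Jacquet module, we get $i_c(n^\natural)=|c|^mi_1(a(c)^{\pm1}n^\natural)$ for some $m\in\hf\BZ$ independent of $n$. This proves the identity with $|\varpi|^{-m}H(\varpi t)+|\varpi|^mH(t/\varpi)$ on the left.

That identity holds in particular for $q=0$ and small $t\neq0$. Choose a parameter with all $\sigma_e$ reducible. Contracting the eigenfunctionals of Sect.~\ref{three} along the edges gives a Hecke eigenfunctional on $j_1(N_\Gamma)=(N_\Gamma)_{\bG^E}$. Applying it and using \eqref{two terms} with generic $\chi$, we find $m=0$.
\end{proof}

A \emph{signed parameter} is a parameter together with a choice, at each vertex, of one of the two functions $\beta_v$ of Theorem~\ref{pants}. It determines the numbers $\kappa_h(\chi)$. It is a \emph{solution} if \eqref{bethe} holds for every edge with reducible $\sigma_e$. The equations for $\chi$ and $\chi^{-1}$ are equivalent.

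Let $X_v(\eta)$ be the set of $\bK$-points of the $v$-th line where all $|t_h|\geq\eta$. Let $X_v$ be the set where all $|t_h|\geq|q_e|^{1/2}$. The sets $X_v$ cover $X_q(\bK)$.

\begin{cor}\label{match}
For $n\in N_\Gamma$ there exists $\eta>0$ with the following property for small $q$. Let $\Psi$ be a joint eigenvector of the $H_x$, $x\in X_q(\bK)$, with $\la[n]_q,\Psi\ra\neq0$. Suppose that its eigenvalue equals $\beta_v$ on each $X_v(\eta)$, for a signed parameter in $\Theta$. Then it equals $\beta_v$ on each $X_v$, and the signed parameter is a solution.
\end{cor}

\begin{proof}
By Proposition~\ref{neck} the eigenvalue $\beta$ satisfies $\beta(\varpi t)+\beta(t/\varpi)=\zeta\beta(t)$ for $|q_e|/\eta_0\leq|t|\leq\eta_0$, with a constant $\zeta$. Take $\eta_0$ so small that Theorem~\ref{pants}(b) applies, and put $\eta=\eta_0|\varpi|^4$.

If $\sigma_e$ is irreducible, $\beta$ vanishes at the end of the neck, hence on all of it. Otherwise \eqref{two terms} shows that $\zeta=\chi(\varpi)+\chi(\varpi)^{-1}$, and so \eqref{two terms} holds along the whole neck. The same is true starting from the other end. Comparing the coefficients of $\chi(t_h)$, with $t_{\bar h}=q_e/t_h$, we get
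$$\frac{\kappa_h(\chi)}{\gamma(0,\chi^{-2})}=\frac{\kappa_{\bar h}(\chi^{-1})\,\chi(q_e)^{-1}}{\gamma(0,\chi^2)},$$
which is \eqref{bethe}.
\end{proof}

\section{Whittaker coefficients}\label{whit}

\ssec{}

We now show that the non-vanishing required in Corollary~\ref{match} can be read off from the eigenvalue. For each $v$ let $B_v$ be a non-empty compact open set of unmarked $\bK$-points of the $v$-th line.

\begin{prop}\label{nonvanishing}
There exists $n\in N_\Gamma$ with the following property for small $q$. If the eigenvalue of an eigenfunction $\Psi$ is non-zero and has constant argument on each $B_v$, then $\la[n]_q,\Psi\ra\neq0$.
\end{prop}

\begin{proof}
Write $X=X_q$, and let $\mathsf g$ be its genus. The sign $\doteq$ will mean equality up to a positive locally constant factor.

For $m>2\mathsf g-2$ let $\CV_m\to\on{Pic}^m(X)$ be the vector bundle with fibers $\on{Ext}^1(\CO,\CL^{-1})$. The map $\CV_m\to\Bun(X)$ is smooth, and the pull-back of $\omega_{\Bun}$ descends to $\on{Pic}^m(X)$. So $\ol\Psi$ gives a locally integrable function on $\CV_m(\bK)$. It is homogeneous of non-zero degree along the fibers, since scaling the extension acts on $\omega_{\Bun}$ with weight $\pm2m$.

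Let $W$ be its fiberwise Fourier transform. The dual fibers are $H^0(\CL\otimes\omega_X)$. By homogeneity, away from the zero section we may regard $W$, up to a positive factor, as a distribution on $X^{(m+2\mathsf g-2)}(\bK)$. Every vector bundle has line subbundles of arbitrarily negative degree, so the pull-back of $\Psi$ is non-zero for some $m$. It cannot be constant along the fibers. Thus $W\neq0$ on some symmetric power.

We claim that for disjoint divisors $D,D'$ with $\deg D'>4\mathsf g-4$,
\begin{equation}\label{rec}
W(D+D')\doteq\beta(D)W(D'),
\end{equation}
as distributions in $(D,D')$. Here $\beta(D)$ is a locally integrable function, equal to a positive multiple of $\prod_{y\in D}\beta(y)$ for reduced $D$.

Consider the correspondence of inclusions $\CE\subset\CE'$ of colength $k=\deg D$. Its two projections are smooth and proper, with Quot schemes as fibers. Over reduced divisors it is the correspondence defining $\prod_{y\in D}H_y$. The complement is the preimage of the discriminant, which is an irreducible divisor in each fiber. So the Beilinson--Drinfeld density becomes smooth and positive after multiplication by a power of the absolute value of the discriminant. With this normalization, $H_\phi=\int\phi(D)\prod_{y\in D}H_y\,dD$ preserves $\CS(\Bun(X))$ for any test function $\phi$. Moreover $\la H_\phi f,\Psi\ra=\la f,\Psi\ra\int\phi\beta$, and all the integrals converge absolutely.

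Take $f$ on $\CV_m$. Outside a set of measure zero, $\CE'$ is an extension of $\CO(D)$ by $\CL^{-1}$, and $\CE$ is its image under the linear surjection
$$\on{pr}_D:H^1(\CL(D)^{-1})\to H^1(\CL^{-1}).$$
The density is constant along these vector spaces, since it comes from an invertible algebraic section. So $H_\phi f$ is represented on $\CV_{m+k}$ by $\int\phi(D)\,f\circ\on{pr}_D\,dD$, with a positive weight depending on $(\CL,D)$. The map dual to $\on{pr}_D$ is $D'\mapsto D+D'$, and addition of disjoint divisors is \'etale. Taking Fourier transforms gives \eqref{rec}.

Let $\CD$ be a compact open set of reduced divisors, each consisting of a fixed large number of points from every $B_v$. For $D_1\in\CD$ and $D_0$ disjoint from it, of degree $>4\mathsf g-4$, \eqref{rec} gives
$$\beta(D_0)W(D_1)\doteq\beta(D_1)W(D_0).$$
Take $D_0$ in the support of $W$ and $D_1$ disjoint from it. We see that $W$ is a non-zero locally integrable function near $D_0$. Hence its support contains a divisor disjoint from any two given members of $\CD$. Using the identity again, we find that on $\CD$ the distribution $W$ is a nowhere vanishing function with constant argument.

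Let $f_q$ be the inverse Fourier transform of the characteristic function of a small neighbourhood of the canonical sections of the $\CO(D)$, $D\in\CD$. We have shown that $\la f_q,\Psi\ra\neq0$. The construction of $f_q$ makes sense in the family, including $q=0$, because $\CL=\CO(D)\otimes\omega^{-1}$ has large degree on every component. So $f_q$ is the continuation of $f_0$, and $f_0=j_1(n)$ for some $n$.
\end{proof}

\section{The Bethe equations}\label{main section}

\ssec{}

Fix $\Gamma$ and $J$. We consider the parameters whose representations $\pi_e$ have $J$-fixed vectors. This covers any given bound on the conductors, and involves finitely many blocks. Let $\Gamma_\sigma$ be the graph obtained from $\Gamma$ by deleting the edges with irreducible $\sigma_e$. Changing the signs of all $\beta_v$ on a connected component of $\Gamma_\sigma$ takes solutions to solutions.

By Lemma~\ref{character} and noetherianity, we can fix a finite set $Y$ of points of degree $2$ on the lines with the following property. Two parameters that have different irreducible representations on some edge are distinguished by some $\beta_y$, $y\in Y$.

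\begin{thm}\label{main}
There exist $\eta>0$, $k$ and $C$ such that the following holds whenever all $\ell_e\geq C$.

\smallskip

\emph{(a)} Let $(\sigma,\beta_v)$ be a solution. After changing the signs on some components of $\Gamma_\sigma$, there is an eigenfunction on $\Bun(X_q)$ whose eigenvalue is $\beta_v$ on each $X_v$ and $\beta_y(\sigma)$ at each $y\in Y$. It lies in the image of $\CS(\Bun(X_q))$, and its eigenvalue determines $\sigma$.

\smallskip

\emph{(b)} Conversely, let $(\sigma,\beta_v)$ be a signed parameter. If some eigenfunction has eigenvalue $\beta_v$ on each $X_v(\eta)$, then $(\sigma,\beta_v)$ is a solution, and the eigenvalue is $\beta_v$ on each $X_v$.

\smallskip

\emph{(c)} For each of our blocks and each $f\in\CC(\ell-C)$, the image of $\Sch(d^kf)$ in $L^2$ is a finite sum of eigenfunctions as in \emph{(a)}.

\smallskip

\emph{(d)} Every solution is a simple root of \eqref{bethe}, and its $\sigma_e$ have real characters.
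\end{thm}

\ssec{}

There are many solutions. If all $\sigma_e$ are irreducible there is no equation, so every such parameter occurs for all small $q$. In general, \eqref{bethe} has the form $X_e^{\ell_e}=S_e$, where $|S_e|=1$ on unitary characters. By the contraction principle there is a solution within $O(1/\min\ell_e)$ of any given unitary parameter.

Part (c) is the density statement of the Introduction. Indeed, the sum over the blocks of the spaces $d^k\CC(\ell-C)$ has codimension $O(\prod\ell_e/\min\ell_e)$ in $\CC(\ell-1)$. On the other hand, by \eqref{gram} and Lemma~\ref{planch}, the image of $\CC(\ell-1)$ in $L^2$ has dimension at least a constant times $\prod\ell_e$.

\ssec{Proof of Theorem~\ref{main}}

We treat one block $\Theta$ at a time, and we may shrink $J$. From now on ``bounded'' means independently of $q$ and of the parameter. The letter $C$ denotes bounded constants, and the $\ell_e$ are large compared to them.

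By \eqref{b}, the functions $\beta_v$ are locally constant uniformly on $\Theta$. So there are finitely many collections $(B_v)$ such that, for every signed parameter, one of them satisfies the hypothesis of Proposition~\ref{nonvanishing}. Applying Corollary~\ref{match} to the resulting elements $n$ proves (b).

For the other assertions we first locate the spectral measure. Let $\Psi\in L^2$ be a joint eigenvector of the $H_x$, $x\in X_q(\bK)$, with eigenvalue $\beta$. Put $\Lambda(f)=\la\Sch(f),\Psi\ra$.

\begin{prop}\label{alternative}
For suitable bounded $k$ and $C$, one of the following holds.

\emph{(i)} $\Lambda(d^kf)=\la H_y\Sch(d^kf),\Psi\ra=0$ for all $f\in\CC(\ell-C)$ and $y\in Y$.

\emph{(ii)} There is a solution $(\sigma,\beta_v)$ in $\Theta$, with real characters, such that $\beta=\beta_v$ on each $X_v$. For $f\in\CC(m)$, $p\in R$ with $m+\deg p\leq\ell-C$, and $y\in Y$,
$$\Lambda(p\,d^kf)=p(\sigma)\Lambda(d^kf),\qquad\la H_y\Sch(d^kf),\Psi\ra=\beta_y(\sigma)\Lambda(d^kf).$$
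\end{prop}

\begin{proof}
For each $e=(h,\bar h)\in E'$ choose finitely many divisors $D=x+x'$, with $x$ close to the marked point $h$, such that the $\beta_D$ have no common zero on $\on{Spec}R[1/d]$. This is possible by \eqref{two terms}. For $\val(c)\in\{0,1\}$ let $D_c$ be obtained from $D$ by multiplying $t_h(x)$ by $c$. By the same formula,
$$z_c\beta_D=\beta_{D_c}+\beta_{D_{1/c}},$$
where $z_c$ acts at $e$. Finitely many such $z_c$ generate $R$.

By Proposition~\ref{sewing}, for some $k_0$ and all these divisors,
$$\Lambda(d^{k_0}\beta_Df)=\beta(D)\Lambda(d^{k_0}f),\qquad f\in\CC(\ell-C),$$
where $\beta(x+x')=\beta(x)\beta(x')$. Suppose that for some $e$ all the chosen $\beta(D)$ vanish. A power of $d$ lies in the ideal generated by the $d^{k_0}\beta_D$, so $\Lambda$ vanishes on $d^{k_1}\CC(\ell-C)$ for a bounded $k_1>k_0$.

Otherwise, for each $e$ choose $D$ with $\beta(D)\neq0$. We get
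$$\Lambda(z_cd^{k_0}f)=\zeta_c\Lambda(d^{k_0}f),\qquad\zeta_c=\frac{\beta(D_c)+\beta(D_{1/c})}{\beta(D)}.$$
The $\zeta_c$ are real, since the $H_x$ are self-adjoint. If they violate one of the finitely many defining relations of $R$, or define a point where $d=0$, then again $\Lambda$ vanishes on $d^{k_1}\CC(\ell-C)$.

So if $\Lambda$ does not vanish there, the $\zeta_c$ define a parameter $\sigma$. By \eqref{cheb} and Lemma~\ref{support} we obtain the first formula in (ii), and we see that $\Lambda$ is already non-zero on $d^{k_1}\CC(C_0)$. Choose $\eta$ as in Corollary~\ref{match} for a basis of this finite-dimensional space. Applying Proposition~\ref{sewing} again gives $\beta(x)\beta(x')=\beta_{x+x'}(\sigma)$ for $x,x'\in X_v(\eta)$. Thus $\beta=\beta_v$ on $X_v(\eta)$ for a suitable choice of signs, and Corollary~\ref{match} applies.

In both cases the statements about $H_y$ follow from Proposition~\ref{sewing}, after increasing $k$.
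\end{proof}

\ssec{}

Let $V'$ be the set of ends of the edges in $E'$. For each $v\in V'$ choose a half-edge $h$ at $v$ belonging to an edge $e\in E'$, and put $\kappa_v=\kappa_h(\chi_e)$. By Theorem~\ref{pants}(c), $\kappa_v^2$ is a unit of $\wt R[1/d]$, and the other $\kappa_h$ at $v$ are units times $\kappa_v$. Let $Z$ be the \'etale cover of $\on{Spec}\wt R[1/d]$, of degree $2^{|V'|}$, obtained by adjoining the $\kappa_v$. The products $\kappa_A=\prod_{v\in A}\kappa_v$, $A\subset V'$, form a basis of its ring of functions over $\wt R[1/d]$. On $Z$ the Bethe equations read
\begin{equation}\label{bethe2}
X_e^{\ell_e}=S_e,\qquad S_e=r_e\kappa_v\kappa_{v'},
\end{equation}
where $v,v'$ are the ends of $e$. The unit $r_e\in\wt R[1/d]$ depends on $q$ only through a root of unity of bounded order.

By Lemma~\ref{planch} and quasi-compactness there are finitely many pairs $(f,f')$ whose functions $\rho$ have no common zero among the parameters. We may assume that they are $J$-biinvariant. Fix one such pair.

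By Theorem~\ref{compact}, $L^2$ has an orthonormal basis of joint eigenvectors $\Psi$ of the $H_x$. To each $\Psi$ of type (ii) assign the weight $\Lambda(d^kf)\ol{\Lambda(d^kf')}$. Spread this weight evenly over the points of $Z$ that represent its solution up to changes of sign on components of $\Gamma_\sigma$. We get an atomic complex measure $\mu$ on $Z$, supported on the solutions of \eqref{bethe2}.

\begin{lem}\label{moments}
There is a bounded $k'$ with the following property. For any fixed $C$, any large enough $\ell$, and any $p\in d^{k'}\wt R$ of degree $\leq\ell_e/2+C$ in each $X_e$,
$$\int p\,\kappa_A\,d\mu=\begin{cases}\CT(p\rho)&\text{if }A=\emptyset,\\0&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{proof}
Choose a maximal forest $F\subset E'$. We first show that
\begin{equation}\label{even}
\int p\,d\mu=\CT(p\rho)
\end{equation}
for all $p\in\wt R$ whose degree is at most $\ell_e+C$ for $e\in F$, and at most $\ell_e/2+C$ for $e\notin F$.

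Both sides are unchanged by symmetrizing $p$, so we may take $p\in R$. By \eqref{cheb} we may take $p=p_1p_2$, where each $p_i$ is a product of elements $z_c$ and has degree at most $\hf\deg p+1$. The $p_i$ are real on unitary parameters and on the support of $\mu$.

Every cycle of $\Gamma$ contains an edge outside $F$. So by Lemma~\ref{support} the supports of $p_1d^kf$ and $p_2d^kf'$ satisfy the inequalities of Lemma~\ref{inj}(b). By \eqref{gram} and Lemma~\ref{planch}, the scalar product of their images under $\Sch$ is $\CT(p\rho)$. By Parseval's identity and Proposition~\ref{alternative} it is also $\int p\,d\mu$. This proves \eqref{even}. All sums converge absolutely, by the Cauchy--Schwarz inequality and the bound $|X_e|^{\pm j}\leq1+|z_{\varpi^j}(\sigma_e)|$.

Let now $A\neq\emptyset$. If $A$ meets some component of $\Gamma_\sigma$ in an odd number of vertices, the integral vanishes by the symmetry of $\mu$. Otherwise $A$ is the boundary modulo $2$ of a non-empty set $B\subset F$. By \eqref{bethe2}, for any signs $s_e=\pm1$ we have on the support of $\mu$
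$$\kappa_A=r\prod_{e\in B}X_e^{s_e\ell_e},$$
where $r$ belongs to a fixed finite set of units of $\wt R[1/d]$. Choose $k'$ so that all $d^{k'}r$ and $d^{k'}\kappa_A^2$ lie in $\wt R$.

We may take $p=d^{k'}\prod X_e^{j_e}$. Choose $s_e$ opposite to the sign of $j_e$. The exponents of $X_e$, $e\in B$, in the resulting expression for $p\kappa_A$ then have absolute value between $\ell_e/2-C$ and $\ell_e+C$. So \eqref{even} applies. The constant term vanishes, because $\rho$ has bounded degree.
\end{proof}

\ssec{}

Let $z^0=(X^0,\kappa^0)\in Z$ be any solution of \eqref{bethe2}. We construct a function that isolates $z^0$ and lies in the range of Lemma~\ref{moments}. Put
$$\theta=\prod_{v\in V'}\frac{1+\kappa_v/\kappa_v^0}2,\qquad Q_e=\frac{X_e^{\ell_e}-(X_e^0)^{\ell_e}}{X_e-X_e^0}.$$
The function $\theta$ equals $1$ at $z^0$ and vanishes at the other points over $X^0$. Regarded as a function of $(z,z^0)\in Z\times Z$, the product $\theta\cdot(S_e-S_e(z^0))$ vanishes on the reduced subscheme $X=X^0$. So it equals $\sum_{e'}a_{ee'}(X_{e'}-X_{e'}^0)$, where the $a_{ee'}$ lie in a fixed finite-dimensional space of functions on $Z$. Therefore
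$$\theta\cdot(X_e^{\ell_e}-S_e)=\sum_{e'}M_{ee'}(X_{e'}-X^0_{e'}),\qquad M_{ee'}=\theta Q_e\delta_{ee'}-a_{ee'}.$$
At a solution with $X\neq X^0$ the matrix $M$ is degenerate. So $\theta\det M$ vanishes at all solutions other than $z^0$. Its value at $z^0$ is the Jacobian of the functions $X_e^{\ell_e}-S_e$.

For a large bounded $k''$ consider
$$P=d^{k''}\,\theta\det M\cdot\prod_eX_e^{-\lfloor\ell_e/2\rfloor}.$$
On one hand, $\int P\,d\mu=\mu(z^0)P(z^0)$. On the other hand, expanding the determinant gives
$$P=\sum_{I\subset E'}P_I\prod_{e\in I}Q_e\prod_eX_e^{-\lfloor\ell_e/2\rfloor},\qquad P_{E'}=d^{k''}\theta^{1+|E'|},$$
where the coefficients of the $\kappa_A$ in $P_I$ lie in $d^{k'}\wt R$ and have bounded degree.

By Lemma~\ref{moments} only the coefficient of $\kappa_\emptyset$ contributes. If $e\notin I$, all exponents of $X_e$ are within a bounded distance of $-\ell_e/2$, and the constant term is zero. For $I=E'$ the coefficient of $\kappa_\emptyset$ is the average of $P_{E'}$ over the fibers of $Z$, and its value at $X^0$ is $2^{-|V'|}d(X^0)^{k''}$. Finally, for any Laurent polynomial $b$ of bounded degree,
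$$\CT\Bigl(b\prod_eQ_eX_e^{-\lfloor\ell_e/2\rfloor}\Bigr)=b(X^0)\prod_e(X_e^0)^{\ell_e-1-\lfloor\ell_e/2\rfloor}.$$
Comparing the two computations, we obtain
\begin{equation}\label{gaudin}
\mu(z^0)\cdot\det\Bigl(\ell_e\delta_{ee'}-X_{e'}\frac{\partial\log S_e}{\partial X_{e'}}\Bigr)(z^0)=2^{-|V'|}\rho(X^0).
\end{equation}

\ssec{}

Choose the pair $(f,f')$ so that $\rho(X^0)\neq0$. Then both factors on the left of \eqref{gaudin} are non-zero. So $z^0$ is a simple root. Moreover, some $\Psi$ of type (ii) with $\Lambda(d^kf)\neq0$ has the solution $z^0$, up to changes of sign on components of $\Gamma_\sigma$. This proves (d). In particular the solutions are isolated, so there are finitely many of them.

Let now $f\in\CC(\ell-C)$ be arbitrary. By Proposition~\ref{alternative}, $\Sch(d^kf)$ has non-zero components in only finitely many joint eigenspaces of the $H_x$, and each of these corresponds to a solution $(\sigma,\beta_v)$. Each component is obtained from $\Sch(d^kf)$ by applying a polynomial in the $H_x$. It therefore lies in the image of $\CS(\Bun(X_q))$. By the same proposition, $H_y$ acts on it by $\beta_y(\sigma)$ for $y\in Y$.

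Consider all vectors in the image of $\CS(\Bun(X_q))$ that have these eigenvalues at $X_q(\bK)$ and at $Y$. By Theorem~\ref{compact} they form a finite-dimensional space. The operators $H_y$, for all closed points $y$, preserve it, commute and are symmetric. So it is spanned by eigenfunctions. This proves (c). Applied to the function $f$ chosen for $z^0$, it gives the existence in (a).

Finally, the eigenvalue determines $\sigma$. By Theorem~\ref{pants}(b) it shows which $\sigma_e$ are reducible and determines those, and its values on $Y$ determine the others. \qed

\end{document}
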